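# Lifting rectangle covers with a six-bit gadget

Claude

*Autonomous unpublished manuscript*

**Abstract.** Göös, Lovett, Meka, Watson and Zuckerman proved that, under composition with the inner product on Θ(log n) bits, rectangles are approximately nonnegative combinations of short conjunctions. Whether a gadget of constant size suffices has remained open. We show that six bits suffice and that the representation can be made exact. This gives constant-gadget lifting theorems for nondeterministic communication and approximate nonnegative rank. It also shows that the level-ℓ Fourier weight of the XOR-fiber of a c-bit protocol is at most $c^{\ell/2}\,\mathrm{polylog}(n)$ for every fixed ℓ. The exponent ℓ/2 is optimal.

## 1. Introduction

### The problem and previous results

Let $F$ be a possibly partial Boolean function on $\{\pm1\}^n$, and let $G$ be a two-party function with values $\pm1$, called the *gadget*. Their composition is
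$$(F\circ G)(X,Y)=F\big(G(X_1,Y_1),\dots,G(X_n,Y_n)\big).$$
Its *rectangle covering number* $\mathrm{rc}(F\circ G)$ is the least number of rectangles that cover all 1-inputs and contain no 0-input. The logarithm of this number is the nondeterministic communication complexity.

The query analogue is the certificate complexity $C(F)$, defined below. We settle the following question.

> Is there a fixed gadget $G$ such that $\log\mathrm{rc}(F\circ G)=\Omega(C(F))$ for all $n$ and all $F$?

Göös, Lovett, Meka, Watson and Zuckerman [2] proved such a bound for the inner product on $\Theta(\log n)$ bits. It follows from their Junta Theorem, which approximates the probability of a rectangle, given the gadget outputs, by a nonnegative combination of short conjunctions. They left open whether constant block length suffices. Kothari, Meka and Raghavendra [3] strengthened the approximation, again with logarithmic block length.

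Reducing the gadget size is a central problem in lifting [4]. Beame and Koroth [5] showed that a natural disperser property, proposed as a route to it, fails for small gadgets.

Constant-size gadgets were known to lift other measures, including approximate degree [6], critical block sensitivity [7] and the classical adversary bound [8]. Pabbaraju [9] recently proved a constant-gadget covering bound for a particular family of unambiguous DNFs. I know of no earlier constant-gadget theorem for the certificate complexity of arbitrary functions.

The recent exponential lower bounds for semidefinite programs [10, 11] concern positive semidefinite rank, which does not bound the covering number from below.

### Definitions

A *subcube* is a vector $\sigma\in\{-1,0,1\}^n$. Its *width* $|\sigma|$ is its number of nonzero entries. For $z\in\{\pm1\}^n$, put $[\sigma](z)=1$ if $z_i=\sigma_i$ whenever $\sigma_i\ne0$, and $[\sigma](z)=0$ otherwise. A *conical $d$-junta* is a nonnegative combination of functions $[\sigma]$ with $|\sigma|\le d$.

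Fix $k\ge3$ and put
$$V=\mathbb F_2^k,\qquad V^*=V\setminus\{0\},\qquad \Omega=V\times V^*,\qquad m=2^k-1,\qquad \lambda=\frac{m-1}{4}.$$
Thus $\lambda=3/2$ for $k=3$, and $\lambda\ge2^{k/6}$ for all $k\ge 3$. Our gadget is
$$G\big((x,q),(y,p)\big)=(-1)^{x\cdot p+y\cdot q},\qquad (x,q),(y,p)\in\Omega .$$
It is a submatrix of $\mathrm{IP}_{2k}$, the inner product gadget on $2k$ bits.

For $z\in\{\pm1\}^n$, let $\mu_z$ be the uniform distribution on the pairs $(X,Y)\in\Omega^n\times\Omega^n$ with $G(X_i,Y_i)=z_i$ for all $i$. Norms $\|\cdot\|_2$ refer to the uniform probability measure.

### Results

**Theorem 1 (exact junta theorem).** For every $n$ and all $f,g:\Omega^n\to\mathbb R_{\ge0}$ there are coefficients $w_\sigma\ge0$ such that
$$\mathbb E_{(X,Y)\sim\mu_z}\,f(X)g(Y)=\sum_\sigma w_\sigma[\sigma](z)\qquad\text{for all }z\in\{\pm1\}^n$$
and
$$\sum_\sigma w_\sigma\lambda^{|\sigma|}\le\|f\|_2\,\|g\|_2 .$$

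We call $\sum_\sigma w_\sigma\lambda^{|\sigma|}$ the *weight* of the representation. Deleting the terms of width greater than $d$ shows that, for every rectangle $R$, the function $z\mapsto\mu_z(R)$ is within $\lambda^{-d-1}$ of a conical $d$-junta. This error does not depend on $n$.

A *certificate* for $F$ is a subcube that contains no 0-input. Let $C(F)$ be the least $d$ such that certificates of width at most $d$ cover all 1-inputs. Let $W(F)$ be the minimum of $\sum_\sigma\lambda^{|\sigma|}$ over all covers of the 1-inputs by certificates. This is a weighted DNF size.

**Theorem 2 (nondeterministic lifting).** For every $k\ge3$ and every partial Boolean function $F$ with at least one 1-input,
$$\max\Big\{\lambda^{C(F)},\ \frac{W(F)}{2(n+1)}\Big\}\le \mathrm{rc}(F\circ \mathrm{IP}_{2k})\le W(F)^{12}.$$
In particular, $\mathrm{rc}(F\circ\mathrm{IP}_6)\ge(3/2)^{C(F)}$.

This answers the question above. It also determines the nondeterministic communication complexity of $F\circ\mathrm{IP}_{2k}$ up to a constant factor and an additive $O(\log n)$. The lower bounds pass to every gadget that contains $G$ as a submatrix, such as the index gadget with $4^k$ positions.

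Theorem 4 in Section 4 gives the corresponding results for approximate nonnegative rank and for the output probabilities of randomized protocols.

Our last result concerns the one-bit XOR gadget. Let $\Pi$ be a randomized protocol with inputs in $\{\pm1\}^n$ and output $\pm1$. Its *XOR-fiber* is $h(z)=\mathbb E\,\Pi(u,uz)$, where $u$ is uniform and the product is coordinatewise. Put $L_\ell(h)=\sum_{|S|=\ell}|\hat h(S)|$.

For $c$-bit protocols, Girish, Raz and Tal [12] proved $L_2(h)=O(c^2)$, and their method gives $O_\ell(c^\ell)$ at level $\ell$. Girish, Sinha, Tal and Wu [13] proved $L_1(h)=O(\sqrt c)$ and $L_2(h)\le c^{3/2}\,\mathrm{polylog}(n)$. They left open whether $c^{\ell/2}\,\mathrm{polylog}(n)$ holds, as it does for decision trees. These are the best previous bounds I know.

**Theorem 3 (Fourier growth).** There is an absolute constant $C_0$ such that, for $n\ge2$, $c\ge1$ and $1\le\ell\le n$, the XOR-fiber of every $c$-bit randomized protocol satisfies
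$$L_\ell(h)\le\big(C_0\,\ell^5(\log n)^{5/2}\sqrt c\,\big)^{\ell}.$$

For fixed $\ell$ the exponent of $c$ is optimal. The players can exchange $\Theta(c)$ coordinates and output a product of $\ell$ majorities on disjoint blocks.

### The idea

Fiorini, Kaibel, Pashkovich and Theis [1], following Yannakakis, build on the fact that a nonnegative factorization has no cancellation. The support of each term lies inside the support of the sum, so every factorization gives a cover. They then bound covers from below by bounding the mass of each admissible rectangle.

We also bound covers from below, using a nonnegative factorization of a different matrix. Its rows and columns are all nonnegative functions on one block, and its entries are $\mathbb E_{\mu_z}fg$. We factor this matrix nonnegatively so that terms depending on $z$ are small. The factors are nonlinear in $f$ and $g$, but they can still be applied to one block after another. Absence of cancellation then turns each rectangle into a family of certificates.

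The induction is in the spirit of Kaibel and Weltge's proof for unique disjointness [14] and of the usual tensorization proof of hypercontractivity.

## 2. Proof of Theorem 1

**Lemma A (one block).** There are a finite set $J$, labels $\tau_j\in\{-1,0,1\}$, and maps $A_j,B_j:\mathbb R_{\ge0}^{\Omega}\to\mathbb R_{\ge0}$ for $j\in J$ such that, for all $f,g:\Omega\to\mathbb R_{\ge0}$ and $z\in\{\pm1\}$,
$$\mathbb E_{\mu_z}fg=\sum_{j\in J}A_j(f)\,B_j(g)\,[\tau_j](z),\tag{1}$$
$$\sum_{j\in J}\lambda^{|\tau_j|}A_j(f)^2=\|f\|_2^2,\qquad \sum_{j\in J}\lambda^{|\tau_j|}B_j(g)^2=\|g\|_2^2.\tag{2}$$

*Proof.* For $p,q\in V^*$ define the following numbers, suppressing their dependence on $p$ and $q$:
$$a=\mathbb E_x f(x,q),\qquad \alpha=\mathbb E_x f(x,q)(-1)^{x\cdot p},$$
$$b=\mathbb E_y g(y,p),\qquad \beta=\mathbb E_y g(y,p)(-1)^{y\cdot q}.$$
Since $f,g\ge0$, we have $|\alpha|\le a$ and $|\beta|\le b$.

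Because $p$ and $q$ are nonzero, every row and every column of $G$ has mean zero. So $\mu_z$ has density $1+zG$ with respect to the uniform measure on $\Omega\times\Omega$, and
$$\mathbb E_{\mu_z}fg=\frac1{m^2}\sum_{p,q\in V^*}(ab+z\alpha\beta).$$

For signs $\varepsilon,\eta$, write $\alpha_\varepsilon=\max(\varepsilon\alpha,0)$ and $\beta_\eta=\max(\eta\beta,0)$. Then
$$ab+z\alpha\beta=\frac12\sum_{\varepsilon=\pm1}(a+\varepsilon|\alpha|)(b-\varepsilon|\beta|)\;+\;2\sum_{\varepsilon,\eta=\pm1}\alpha_\varepsilon\beta_\eta\,\mathbf 1[z=\varepsilon\eta].$$
Indeed, the first part of the right side equals $ab-|\alpha\beta|$, and the second equals $|\alpha\beta|+z\alpha\beta$.

Accordingly, let $J$ have six elements for each pair $(p,q)$:

| index $j$ | $\tau_j$ | $A_j(f)$ | $B_j(g)$ |
|---|---|---|---|
| $(p,q,\varepsilon)$ | $0$ | $(a+\varepsilon\lvert\alpha\rvert)/(\sqrt2\,m)$ | $(b-\varepsilon\lvert\beta\rvert)/(\sqrt2\,m)$ |
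| $(p,q,\varepsilon,\eta)$ | $\varepsilon\eta$ | $\sqrt2\,\alpha_\varepsilon/m$ | $\sqrt2\,\beta_\eta/m$ |

All these values are nonnegative, $A_j$ depends only on $f$, and $B_j$ depends only on $g$. Equation (1) follows.

For (2), the two indices of the first kind contribute $(a^2+\alpha^2)/m^2$. The four of the second kind contribute $4\lambda\alpha^2/m^2$. Since $1+4\lambda=m$ and $a$ does not depend on $p$,
$$\sum_j\lambda^{|\tau_j|}A_j(f)^2=\frac1{m^2}\sum_{p,q\in V^*}(a^2+m\alpha^2)=\frac1m\sum_{q\in V^*}\Big(a^2+\sum_{p\in V^*}\alpha^2\Big).$$
By Parseval's identity on $V$, the last bracket equals $\mathbb E_xf(x,q)^2$. So the total is $\|f\|_2^2$. The computation for $g$ is the same. ∎

*Proof of Theorem 1.* We use induction on $n$. For $n=0$, the functions $f$ and $g$ are nonnegative numbers, and the single coefficient is $fg$.

For $n\ge1$, write $X=(X_1,X')$, $Y=(Y_1,Y')$ and $z=(z_1,z')$. Define nonnegative functions on $\Omega^{n-1}$ by
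$$f_j(X')=A_j\big(f(\cdot,X')\big),\qquad g_j(Y')=B_j\big(g(\cdot,Y')\big).$$
We have $\mu_z=\mu_{z_1}\otimes\mu_{z'}$. Apply (1) for each fixed $(X',Y')$, and then average over $\mu_{z'}$:
$$\mathbb E_{\mu_z}fg=\sum_j[\tau_j](z_1)\;\mathbb E_{\mu_{z'}}f_jg_j .$$

By induction, each function $z'\mapsto\mathbb E_{\mu_{z'}}f_jg_j$ has a nonnegative representation of weight at most $\|f_j\|_2\|g_j\|_2$. Substituting these gives a nonnegative representation of $\mathbb E_{\mu_z}fg$. By Cauchy–Schwarz, its weight is at most
$$\sum_j\lambda^{|\tau_j|}\|f_j\|_2\|g_j\|_2\le\Big(\sum_j\lambda^{|\tau_j|}\|f_j\|_2^2\Big)^{1/2}\Big(\sum_j\lambda^{|\tau_j|}\|g_j\|_2^2\Big)^{1/2}.$$
Averaging (2) over uniform $X'$ and uniform $Y'$ shows that the right side is $\|f\|_2\|g\|_2$. ∎

*Remark.* Theorem 1 would be false for the uniform distributions on the fibers of the full matrix $\mathrm{IP}_{2k}$. Let $g=1$, and let $f$ indicate that Alice has no zero block. Then the expectation is 1 at $z=(-1,\dots,-1)$, while $\|f\|_2\to0$ as $n\to\infty$. Passing to the balanced submatrix $G$ removes this obstruction, and lower bounds for a submatrix apply to the full matrix.

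## 3. Proof of Theorem 2

Take a cover of $F\circ\mathrm{IP}_{2k}$ by $r$ rectangles that contain no 0-input, and restrict them to $\Omega^n\times\Omega^n$. Apply Theorem 1 to each rectangle $R_i$, with $f$ and $g$ the indicators of its sides. Adding the representations gives
$$\sum_{i=1}^r\mu_z(R_i)=\sum_\sigma w_\sigma[\sigma](z),\qquad w_\sigma\ge0,\qquad\sum_\sigma w_\sigma\lambda^{|\sigma|}\le r.$$
The left side is at least 1 when $F(z)=1$, and it is 0 when $F(z)=0$. There is no cancellation, so every $\sigma$ with $w_\sigma>0$ is a certificate.

*First lower bound.* Choose a 1-input $z$ that lies in no certificate of width less than $C(F)$. Then
$$1\le\sum_\sigma w_\sigma[\sigma](z)\le\lambda^{-C(F)}\,r.$$

*Second lower bound.* We round the fractional cover $(w_\sigma)$ in the standard way. Select each $\sigma$ independently with probability $\min\{1,(n+1)w_\sigma\}$. A given 1-input is left uncovered with probability at most $e^{-(n+1)}$. So the selection fails to be a cover with probability at most $2^ne^{-(n+1)}<1/2$.

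By Markov's inequality, the sum of $\lambda^{|\sigma|}$ over the selection exceeds $2(n+1)r$ with probability at most $1/2$. Hence $W(F)\le2(n+1)r$.

*Upper bound.* The inputs whose gadget values lie in $\sigma$ form a union of at most $4^{k|\sigma|}$ rectangles, one for each value of Alice's blocks on the support of $\sigma$. Since $4^k\le\lambda^{12}$, a cover attaining $W(F)$ gives
$$\mathrm{rc}(F\circ\mathrm{IP}_{2k})\le\sum_\sigma\lambda^{12|\sigma|}\le W(F)^{12}.\qquad∎$$

## 4. Nonnegative rank and randomized protocols

A *$c$-bit randomized protocol* is a distribution over deterministic protocols of depth at most $c$ whose leaves are labelled from a finite set of outputs. This includes private-coin protocols.

For a possibly partial function $\varphi:\{\pm1\}^n\to[0,1]$, let $\deg^+_\epsilon(\varphi)$ be the least $d$ such that some conical $d$-junta is within $\epsilon$ of $\varphi$ on its domain.

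**Theorem 4.** Let $k\ge3$, $\epsilon\ge0$ and $0<\delta\le1$.

**(a)** For every $c$-bit randomized protocol on $\Omega^n\times\Omega^n$ there are $w_{\sigma,o}\ge0$ such that, for all $z$ and all outputs $o$,
$$\Pr_{\mu_z}[\text{the output is }o]=\sum_\sigma w_{\sigma,o}[\sigma](z),\qquad\text{and}\qquad\sum_{\sigma,o}w_{\sigma,o}\lambda^{|\sigma|}\le2^{c/2}.$$

**(b)** If a $c$-bit randomized protocol computes the partial Boolean function $F\circ\mathrm{IP}_{2k}$ with error $\epsilon$, then
$$2^{c/2}\ge\delta\,\lambda^{\deg^+_{\epsilon+\delta}(F)}.$$

**(c)** If $\varphi$ is total, and a matrix $M$ of nonnegative rank $r\ge1$ is entrywise within $\epsilon$ of $\varphi\circ\mathrm{IP}_{2k}$, then
$$(1+\epsilon)\sqrt r\ge\delta\,\lambda^{\deg^+_{\epsilon+\delta}(\varphi)}.$$

*Proof.* (a) A deterministic protocol partitions $\Omega^n\times\Omega^n$ into at most $2^c$ rectangles, whose densities $\rho_i$ sum to 1. Theorem 1 represents the $i$-th rectangle with weight at most $\sqrt{\rho_i}$, and $\sum_i\sqrt{\rho_i}\le2^{c/2}$. Group the rectangles by output, and average over the deterministic protocols.

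(b) Let $D=\deg^+_{\epsilon+\delta}(F)$. The case $D=0$ is trivial. Otherwise, represent the acceptance probability by (a) and delete all terms of width at least $D$. This changes each value by at most $2^{c/2}\lambda^{-D}$. What remains is a conical $(D-1)$-junta, so it differs from $F$ by more than $\epsilon+\delta$ somewhere on the domain. Hence $2^{c/2}\lambda^{-D}>\delta$.

(c) Restrict $M$ to $\Omega^n\times\Omega^n$ and write $M=\sum_{i=1}^r f_i\otimes g_i$ with $f_i,g_i\ge0$. Pointwise, $\sum_i(f_i\otimes g_i)^2\le M^2$. Therefore
$$\sum_i\|f_i\|_2\|g_i\|_2\le\sqrt r\,\|M\|_2\le(1+\epsilon)\sqrt r.$$
By Theorem 1, the function $z\mapsto\mathbb E_{\mu_z}M$ has a representation of at most this weight. This function is within $\epsilon$ of $\varphi$. Truncate as in (b). ∎

## 5. Proof of Theorem 3

We first prove a moment bound for random subcubes. Write $\sigma^S=\prod_{i\in S}\sigma_i$.

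**Lemma B.** Let $n\ge2$, $c\ge1$ and $1\le\ell\le n$. Let $\sigma$ be a random element of $\{-1,0,1\}^n$ such that $\mathbb E\,\sigma^S=0$ for all $S\neq\emptyset$ and $\mathbb E\,e^{|\sigma|}\le e^c$. Let
$$Q=\sum_{i_1,\dots,i_\ell\in[n]}a(i_1,\dots,i_\ell)\,\sigma_{i_1}\cdots\sigma_{i_\ell},\qquad |a(i_1,\dots,i_\ell)|\le1.$$
Then $\mathbb E|Q|\le\big(C_1\ell^5(\log n)^{5/2}\sqrt c\,\big)^\ell$ for an absolute constant $C_1$.

*Proof.* A *slice of degree $j$*, for $1\le j\le\ell$, is obtained by fixing $\ell-j$ of the arguments of $a$ and summing the other $j$ against $\sigma$. There are at most $(n+1)^\ell$ slices, and $Q$ is one of them. Put
$$L=\lceil\log_2(n+1)\rceil,\qquad T=100\,\ell^2L,\qquad K=80\,T^2,$$
and define the random variable
$$R=\max\Big\{K\sqrt{1+|\sigma|},\ \max_{P\text{ a slice}}|P|^{1/\deg P}\Big\}.$$
Then $1\le R\le Kn$. We will bound $\mathbb E R^T$.

*Step 1: a power of a slice is close to its multilinear part.* Fix a slice $P$ of degree $j$. Let $t$ be the least even integer with $N:=jt\ge T$. Then $N\le T+2\ell\le2T$ and $t\ge T/\ell$.

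Expand $P^t$ as a sum over assignments of indices to $N$ slots, with $j$ slots in each of the $t$ factors. Let $H$ be the part of this sum in which all $N$ indices are distinct. By hypothesis, $\mathbb EH=0$.

For a permutation $\pi$ of the slots, let $P_\pi$ be the part of the sum in which the assignment is constant on each cycle of $\pi$. The signs of the permutations that preserve a given assignment sum to 1 if its indices are distinct, and to 0 otherwise. Hence
$$H=\sum_\pi\operatorname{sgn}(\pi)P_\pi,\qquad P_{\mathrm{id}}=P^t.$$

Suppose that $\pi$ moves $s$ slots, and that these lie in exactly $r$ of the factors. Then $\pi$ has at most $s/2$ nontrivial cycles. Only indices in the support of $\sigma$ contribute, so there are at most $(1+|\sigma|)^{s/2}\le(R/K)^s$ relevant assignments to these cycles.

Fix one such assignment and sum over the unmoved slots. Each of the $t-r$ untouched factors gives $P$. A touched factor with $j'$ unmoved slots gives, up to sign, a slice of degree $j'$, or a single coefficient if $j'=0$. Its absolute value is thus at most $R^{j'}$. The touched factors have $jr-s$ unmoved slots in total, so
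$$|P_\pi|\le|P|^{t-r}R^{jr}K^{-s}.$$

At most $N^s$ permutations move exactly a given set of $s$ slots. Summing over all nonempty sets of slots, factor by factor, gives
$$|H-P^t|\le(|P|+\theta R^j)^t-P^t,\qquad\text{where }\theta=(1+N/K)^j-1.\tag{3}$$
Since $jN/K\le1$, we have $\theta\le2jN/K$. Hence $t\theta\le2N^2/K\le1/10$.

*Step 2: a moment inequality.* If $|P|\ge4t\theta R^j$, then (3) gives $H\ge(2-e^{1/4})P^t\ge P^t/2$. Otherwise, $(|P|+\theta R^j)^t\le(5t\theta R^j)^t\le2^{-t}R^N$. In both cases,
$$H\ge\tfrac12P^t-2^{-t}R^N.$$
Taking expectations, and using $N\le T+2\ell$ and $1\le R\le Kn$, we obtain
$$\mathbb EP^t\le2^{1-T/\ell}(Kn)^{2\ell}\,\mathbb ER^T.\tag{4}$$

*Step 3: summing over slices.* If the maximum defining $R$ is attained at the slice $P$, then $R^T\le R^N=P^t$. So (4) gives
$$\mathbb ER^T\le K^T\,\mathbb E(1+|\sigma|)^{T/2}+(n+1)^\ell\,2^{1-T/\ell}(Kn)^{2\ell}\,\mathbb ER^T.$$
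Since $L\ge2$ and $\ell\le n$, we have $\log_2K\le20+6L\le16L$. The coefficient of $\mathbb ER^T$ on the right is therefore at most $2^{1-65\ell L}\le1/2$. Thus
$$\mathbb ER^T\le2K^T\,\mathbb E(1+|\sigma|)^{T/2}.$$

By Markov's inequality, $\Pr[|\sigma|\ge c+u]\le e^{-u}$ for $u\ge0$. So the $L^{T/2}$ norm of $1+|\sigma|$ is at most $1+c+T/2\le2cT$. Finally,
$$\mathbb E|Q|\le\mathbb ER^\ell\le(\mathbb ER^T)^{\ell/T}\le\big(2K\sqrt{2cT}\,\big)^\ell,$$
and $K\sqrt T=O(\ell^5L^{5/2})$. ∎

*Proof of Theorem 3.* Take $k=3$ and fix $p_0,q_0\in V^*$. The players convert each block of a gadget input into a sign, without communication:

- Alice maps $(x,q)$ to $u=(-1)^{x\cdot p_0}$ if $q=q_0$, and to a fresh random sign otherwise.
- Bob maps $(y,p)$ to $v=(-1)^{y\cdot q_0}$ if $p=p_0$, and to a fresh random sign otherwise.

Under $\mu_z$, the blocks are independent, and in block $i$ we have $\mathbb Eu=\mathbb Ev=0$ and $\mathbb E\,uv=z_i/49$. These three moments determine the law of $(u,v)$: the sign $u$ is uniform and independent of $uv$.

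Running $\Pi$ on the resulting strings therefore gives a $c$-bit protocol whose expected output under $\mu_z$ is
$$\sum_S49^{-|S|}\,\hat h(S)\,z^S.$$

Apply Theorem 4(a) to this protocol. Put $w_\sigma=w_{\sigma,1}+w_{\sigma,-1}$ and $w'_\sigma=w_{\sigma,1}-w_{\sigma,-1}$. Then $|w'_\sigma|\le w_\sigma$, and
$$\sum_\sigma w_\sigma[\sigma](z)=1,\qquad\sum_\sigma w'_\sigma[\sigma](z)=\sum_S49^{-|S|}\hat h(S)z^S.\tag{5}$$

Now use $[\sigma](z)=2^{-|\sigma|}\sum_S\sigma^Sz^S$ and compare Fourier coefficients. The first identity in (5) says that the numbers $w_\sigma2^{-|\sigma|}$ form a probability distribution under which $\mathbb E\,\sigma^S=0$ for all $S\ne\emptyset$. Since $\lambda=3/2$, this distribution also satisfies
$$\mathbb E\,e^{|\sigma|}\le\mathbb E\,3^{|\sigma|}=\sum_\sigma w_\sigma\lambda^{|\sigma|}\le2^{c/2}\le e^c.$$

The second identity in (5) gives
$$49^{-\ell}L_\ell(h)=\sum_\sigma w'_\sigma2^{-|\sigma|}\sum_{|S|=\ell}\operatorname{sgn}(\hat h(S))\,\sigma^S\le\mathbb E\,\Big|\sum_{|S|=\ell}\operatorname{sgn}(\hat h(S))\,\sigma^S\Big|.$$
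Apply Lemma B, with $a$ supported on increasing tuples, and take $C_0=49C_1$. ∎

## 6. What remains open

Theorem 4(a) converts a protocol into a nonnegative combination of subcubes, which need not come from a decision tree. Constant-gadget lifting of deterministic or randomized decision-tree depth is therefore not proved here.
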